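# Equivariant special values for multiquadratic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L/K$ be a multiquadratic extension of number fields with group $G$. We prove the equivariant Tamagawa number conjecture at $s=0$ with coefficients in $\mathbb Z[G]/(1+c)$, whenever $c$ lies in the decomposition groups of the ramified and dyadic places. The base field and the signature are arbitrary. We also prove the Rubin–Stark conjecture for $L/K$ and any set of split places, provided that the remaining places of $S$ are at least two in number and include the dyadic ones. The required congruences between class numbers come from a fixed point formula in $2$-adic $K$-theory.

**Contents.** 1. Introduction. 2. The defect of a quadratic character. 3. An arithmetic quotient with an involution. 4. The fundamental class. 5. Kummer classes and integrality. 6. Congruences when a dyadic degree is large. 7. Descent through cubic and quartic fields. 8. Special values at $s=0$. Appendix A. Products modulo a zero divisor.

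## 1. Introduction

Let $L/K$ be a Galois extension of number fields whose group $G$ has exponent $2$. The Weil-étale cohomology of the torus $\operatorname{Res}_{L/K}\mathbb G_m$ is a perfect complex of $\mathbb Z[G]$-modules. The leading terms at $s=0$ of the $L$-functions of $L/K$ define a *zeta element* in its real determinant.

The special value formulas for $\mathbb Z$-constructible sheaves [Mor23] and for constructible tori [MS25] compute the Artin $L$-function of one rational representation at a time, at $s=0$ and at $s=1$ respectively. In our setting the formula at $s=0$, which goes back to Tate [Tat84], says that the zeta element is a basis over the maximal order of $\mathbb Q[G]$. The equivariant Tamagawa number conjecture of Burns–Flach [BF01] predicts that it is a basis over $\mathbb Z[G]$. The difference is a system of congruences, modulo arbitrarily high powers of $2$, between the class numbers and units of the quadratic subfields of $L/K$. Among abelian groups, those of exponent $2$ are exactly the ones for which the conjecture never contains an open case of Stark's conjecture.

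**Theorem 1** (Theorem 8.1). *Let $K$ be any number field, $L/K$ a multiquadratic extension and $1\ne c\in G$. Suppose that $c$ lies in the decomposition group of every place of $K$ that divides $2$ or ramifies in $L$. Then the equivariant Tamagawa number conjecture at $s=0$ holds for $L/K$ with coefficients in $\mathbb Z[G]/(1+c)$.*

Here a real place that becomes complex counts as ramified. The order of vanishing of the $L$-functions is unrestricted.

The conjecture is known for abelian extensions of $\mathbb Q$ [BG03, Fla11], and in large part over imaginary quadratic fields [BH23]. Dasgupta–Kakde–Silliman [DKS23] proved its minus part for abelian CM extensions of totally real fields. Their result contains the case of Theorem 1 where $K$ is totally real and $c$ is complex conjugation. These proofs rest on cyclotomic units, elliptic units and Hilbert modular forms, none of which is available over a general base field.

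Our second result needs no element $c$.

**Theorem 2** (Theorem 8.3). *Let $L/K$ be a multiquadratic extension of number fields, and let $(S,T,V)$ be as in the Rubin–Stark conjecture, $V$ being the chosen set of split places. If $S\setminus V$ has at least two elements and contains the dyadic places, then the Rubin–Stark conjecture holds for $(L/K,S,T,V)$.*

The set $V$ may contain both finite and infinite places. Rubin [Rub96] proved his conjecture for quadratic extensions. For multiquadratic extensions there are partial results on it and on its variants by Sands [San84, San04], Dummit–Sands–Tangedal [DST03] and Buckingham [Buc14].

Both theorems follow from one statement about the function $u_K\colon K^\times/K^{\times2}\to\mathbb Z_2^\times$ that compares the zeta element with a basis of the determinant (Theorem 7.2). Its proof has three steps.

First, the relative class numbers and regulators of all the fields $K(\sqrt a)$ in a family appear together in the fixed set of an involution on a quaternionic arithmetic quotient. For definite algebras this goes back to Eichler. Rigidity in algebraic $K$-theory gives classes on the whole quotient that restrict to Kummer classes on the fixed tori. Pairing them with a fundamental class gives a $2$-adic integer, and the fixed point formula turns this into a congruence. As in Conner–Floyd [CF64], the modulus grows with the codimension of the fixed set.

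Second, when some dyadic place has large degree compared with the $2$-rank of the class group and the number of bad places, auxiliary primes remove everything except $u_K$ from this congruence.

Third, the relation between a quartic field and its cubic resolvent reduces an arbitrary base field to fields of that kind. The class groups are kept under control by a theorem of Bhargava–Shankar–Wang [BSW15].

We do not obtain the conjecture over the whole ring $\mathbb Z[G]$. Characters that split at a dyadic or ramified place, and in particular the trivial character, do not occur in our fixed sets.

## 2. The defect of a quadratic character

We will rewrite both conjectures as congruences for a single function.

Write $H=K^\times/K^{\times2}$ and $H_v=K_v^\times/K_v^{\times2}$ additively. Let $a_v\in H_v$ be the image of $a\in H$, let $\chi_a$ be the character of $K(\sqrt a)/K$, and let $\langle\,,\rangle_v$ be the $\mathbb F_2$-valued Hilbert symbol. For a finite set $S$ containing the archimedean and dyadic places, let $H_S\subset H$ consist of the classes of even valuation outside $S$. We use the following form of Poitou–Tate duality [Mil06, I.4.10].

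> **(PT)** The image of $H_S$ in $\bigoplus_{v\in S}H_v$ is its own annihilator. The kernel has dimension $\operatorname{rk}_2\operatorname{Cl}_S(K)$, and $\dim H_S=|S|+\operatorname{rk}_2\operatorname{Cl}_S(K)$.

In particular, the image of $H_S$ in a single $H_v$, $v\in S$, contains its annihilator. It therefore has dimension at least $\frac12\dim H_v$.

**Definition 2.1.** For a finite affine subspace $A\subset H$, let $\mathcal O(A)$ be the $\mathbb Z_2$-span of the restrictions to $A$ of the characters $H\to\{\pm1\}$.

If $W\subset H$ is a finite subgroup and $G=\operatorname{Gal}(K(\sqrt W)/K)$, then $\mathcal O(W)=\mathbb Z_2[G]$. If $A=\{a\in W:\chi_a(c)=-1\}$, then $\mathcal O(A)=\mathbb Z_2[G]/(1+c)$. The ring $\mathcal O(A)$ is finite over $\mathbb Z_2$, so an element of it with values in $\mathbb Z_2^\times$ is invertible. Every $f\in\mathcal O(A)$ satisfies $\sum_Af\equiv0 \pmod{|A|}$. Put
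$$D_f(a;e_1,\dots,e_k)=\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}f\Bigl(a+\sum_{l\in I}e_l\Bigr).$$

**Lemma 2.2.** *A function $f\colon A\to\mathbb Z_2$ lies in $\mathcal O(A)$ if and only if $D_f(a;e_1,\dots,e_k)\equiv0\pmod{2^k}$ for all $a\in A$ and all independent directions $e_1,\dots,e_k$ of $A$.*

*Proof.* Choose an origin $a$ and a basis of directions, giving coordinates $x_l\colon A\to\{0,1\}$. The functions $2^{|I|}\prod_{l\in I}x_l$ form a basis of $\mathcal O(A)$. The coefficient of $\prod_{l\in I}x_l$ in $f$ is $\pm D_f(a;(e_l)_{l\in I})$. ∎

Let $L=K(\sqrt W)$. Let $S$ be a finite set of places containing the archimedean and ramified ones. Let $T$ be a finite set disjoint from $S$ such that the group $U_{S,T}$ of $S$-units of $L$ congruent to $1$ above $T$ is torsion-free. The $T$-modified Weil-étale complex $C_{S,T}$ of [BKS16, §2] is perfect over $\mathbb Z[G]$ and has cohomology in degrees $0$ and $1$. One has $H^0(C_{S,T})=U_{S,T}$ and an exact sequence
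$$0\to\operatorname{Cl}_S^T(L)\to H^1(C_{S,T})\to X_S\to0. \tag{2.1}$$
Here $\operatorname{Cl}^T_S(L)$ is the ray class group of $\mathcal O_{L,S}$ modulo $T$, and $X_S$ is the group of degree zero divisors on the places of $L$ above $S$. Fix an isomorphism $\mathbb C\simeq\mathbb C_2$.

**Proposition 2.3.** *There are functions $u_K\colon K^\times/K^{\times2}\to\mathbb Z_2^\times$, one for each number field $K$, with the following properties.*

1. *One has $u_K(a)=u(\operatorname{Ind}_K^{\mathbb Q}\chi_a)$ for a homomorphism $u$ from the group of virtual Artin characters of $\mathbb Q$ to $\mathbb C_2^\times$.*
2. *For $L=K(\sqrt W)$ and any $S,T$, the zeta element is $u_K|_W$ times a basis of $\det_{\mathbb Z_2[G]}(C_{S,T}\otimes\mathbb Z_2)$.*

*Proof.* For a finite Galois extension of number fields with group $\mathcal G$, the equivariant Tamagawa number at $s=0$ is a class in $K_0(\mathbb Z[\mathcal G],\mathbb R)$. It is compatible with passage to subgroups and quotients [BF01, §4.4]. Its image in
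$$K_0(\mathbb Z_2[\mathcal G],\mathbb C_2)=\operatorname{Hom}(R(\mathcal G),\mathbb C_2^\times)/\operatorname{Det}K_1(\mathbb Z_2[\mathcal G])$$
is a compact set of homomorphisms, and the two compatibilities correspond to induction and inflation of characters. Choose $u$ in the inverse limit of these sets over all finite Galois extensions of $\mathbb Q$.

For abelian $G$ this class is the ratio between the zeta element and a basis of the determinant, independently of $S$ and $T$ [BKS16, Prop. 3.4 and its proof]. We normalize its sign so that (2) holds. For rational characters the class is rational and vanishes over the maximal order [Tat84, II.6.8]. Hence $u_K(a)\in\mathbb Z_2^\times$. ∎

The last fact also settles both conjectures after inverting $2$, so we work over $\mathbb Z_2$ from now on.

Let $V=\{v_1,\dots,v_r\}\subset S$ consist of places split in $L$, and choose $w_k\mid v_k$. Put $\Sigma=S\setminus V$ and assume $|\Sigma|\ge2$. For $\varphi_1,\dots,\varphi_r\in\operatorname{Hom}(U_{S,T},\mathbb Z_2)$, define a function $\Theta_\varphi$ on $W$ as follows. If $a_v=0$ for some $v\in\Sigma$, then $\Theta_\varphi(a)=0$. Otherwise
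$$\Theta_\varphi(a)=L^*_{S,T}(\chi_a,0)\,\frac{\det(\varphi_k(x_l))}{\det(-\log|x_l|_{w_k})}, \tag{2.2}$$
where $x_1,\dots,x_r$ is any basis of the $\chi_a$-eigenspace of $U_{S,T}\otimes\mathbb Q$.

This function is the value of the Rubin–Stark element on the equivariant functionals $x\mapsto\sum_\sigma\varphi_k(\sigma x)\sigma^{-1}$. Let $\mathcal I_{S,T,V}$ be the $\mathbb Z_2[G]$-module generated by the $\Theta_\varphi$. The $2$-part of the Rubin–Stark conjecture [Rub96, Conj. B′] is the inclusion $\mathcal I_{S,T,V}\subset\mathbb Z_2[G]$.

For a place $v$, let $G_v$ be its decomposition group and $I_v\subset\mathbb Z_2[G]$ the ideal generated by the $1-g$ with $g\in G_v$.

**Proposition 2.4.** *We have $\mathcal I_{S,T,V}=u_K\cdot\operatorname{Fitt}^r(H^1(C_{S,T})\otimes\mathbb Z_2)$. For any $v_0\in\Sigma$,*
$$\mathcal I_{S,T,V}\subset u_K\prod_{v\in\Sigma\setminus\{v_0\}}I_v,$$
*with equality if $G_{v_0}=G$ and $\operatorname{Cl}^T_S(L)$ has odd order.*

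*Proof.* The first assertion is the computation of [BKS16, §5.4, Thms. 5.14 and 7.5], which is linear in the zeta element. One represents $C_{S,T}\otimes\mathbb Z_2$ by an endomorphism $(\psi_1,\dots,\psi_d)$ of a free module with basis $b_1,\dots,b_d$, such that $\psi_1=\dots=\psi_r=0$. Up to a unit of $\mathbb Z_2[G]$, the Rubin–Stark element is then
$$u_K\cdot(\psi_{r+1}\wedge\dots\wedge\psi_d)(b_1\wedge\dots\wedge b_d).$$
Its values generate $u_K$ times the ideal of minors of size $d-r$.

Next, $X_S\simeq\mathbb Z[G]^r\oplus X_\Sigma$. The projection $X_\Sigma\to\bigoplus_{v\in\Sigma\setminus\{v_0\}}\mathbb Z[G/G_v]$ is surjective, and bijective if $G_{v_0}=G$. The remaining assertions follow from (2.1). ∎

## 3. An arithmetic quotient with an involution

We will realize the leading terms in (2.2) as volumes of fixed sets. In Sections 3–5 we fix a finite set $S=\Sigma\sqcup V$ containing the archimedean places and satisfying:

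> **(∗)** $\Sigma$ contains the dyadic places, contains no complex place and has even cardinality, and $H_S\to\bigoplus_{v\in\Sigma}H_v$ is injective.

Put $r=|V|$, $W=\{a\in H_S:a_v=0\text{ for all }v\in V\}$ and $L=K(\sqrt W)$. By (PT) and (∗), the group $H_S$ has order $2^{|S|}$ and surjects onto $\bigoplus_{v\in V}H_v$. Hence
$$\prod_{v\in V}\frac{|H_v|}2=\frac{2^{|\Sigma|}}{|W|}. \tag{3.1}$$

Let $T=\{\mathfrak q\}$, where $\mathfrak q\notin S$ has norm $q$ and residue characteristic $\ell$. We assume $\ell>2[K:\mathbb Q]+1$ and $\ell\nmid|\mu(L)|$. Put $W^-=\{a\in W:a_{\mathfrak q}\ne0\}$. Fix embeddings of $\bar K$ into $\mathbb C$ and into $\bar K_v$ for $v\in V\cup T$. They determine the places $w_k$, and a prime $\mathfrak Q_0$ of $\bar K$ above $\mathfrak q$.

Let $D$ be the quaternion algebra over $K$ ramified exactly at $\Sigma$, and let $\mathbf G=\mathrm{PGL}_1(D)$. Let $\Gamma$ be the preimage of $\mathbf G(K)$ in $\mathrm{SL}_1(D)(\bar K)\simeq\mathrm{SL}_2(\bar K)$. For $v\in V\cup T$, let $\widetilde G_v$ be the preimage of $\mathbf G(K_v)=\mathrm{PGL}_2(K_v)$ in $\mathrm{SL}_2(\bar K_v)$. These groups are central extensions by $\pm1$, and $\Gamma$ maps to each $\widetilde G_v$.

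The principal congruence subgroup of $\mathrm{PGL}_2(\mathcal O_{\mathfrak q})$ is pro-$\ell$, so it lifts uniquely to a subgroup $\mathcal K\subset\widetilde G_{\mathfrak q}$. Choose a nonscalar $J\in\mathrm{GL}_2(\mathcal O_{\mathfrak q})$ whose square is a nonsquare unit of $\mathcal O_{\mathfrak q}$. The element $j=J/\sqrt{\det J}$ generates a cyclic group $C$ of order $4$, which normalizes $\mathcal K$.

For $v\in V$, let $Z_v$ be hyperbolic $3$-space, the hyperbolic plane or the Bruhat–Tits tree, according as $v$ is complex, real or finite.

**Definition 3.1.** Put $Z=\prod_{v\in V}Z_v$ and
$$Y=\widetilde G_{\mathfrak q}/\mathcal K\times{\prod_{v\notin S\cup T}}'\,\mathrm{PGL}_2(K_v)/\mathrm{PGL}_2(\mathcal O_v),\qquad \mathcal X=\Gamma\backslash(Z\times Y).$$
The group $C$ acts on $\mathcal X$, with $j$ acting by $y\mapsto yj^{-1}$.

The action of $\Gamma$ is proper because $\mathbf G(K_v)$ is compact for $v\in\Sigma$. It is cocompact because $D$ is a division algebra. Its stabilizers are finite $\ell$-groups, and $\mathbf G(K)$ has no element of order $\ell$, so it is free. Thus $\mathcal X$ is a finite $C$-CW complex, on which $j^2=-1$ acts trivially.

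A point $[z,y]$ is fixed by $j$ exactly when some $g\in\Gamma$ satisfies $gz=z$ and $gy=yj$. Such a $g$ is unique and has order $4$. Its image in $\mathbf G(K)$ is represented by a pure quaternion, whose square defines a class $a\in H$. This gives a decomposition $\mathcal X^j=\coprod_a\mathcal X_a$.

The connected centralizer of $g$ in $\mathbf G$ is the torus $\mathbf T=\operatorname{Res}_{E/K}\mathbb G_m/\mathbb G_m$, where $E=K(\sqrt a)$. Let $\alpha$ be the root of $\mathbf T$ given by the eigenvalue on the $i$-eigenline of $g$ divided by the eigenvalue on the other line.

Let $v\in V$; it is not dyadic. If $a_v\ne0$, then $Z_v^g$ is a point. If $a_v=0$, it is a line. We give this line the orientation and length for which $x\in\mathbf T(K_v)$ translates by $\log|\alpha(x)|_v$.

**Proposition 3.2.** *Suppose that $a_v=0$ for all $v\in V$. Then $\mathcal X_a$ is empty unless $a\in W^-$ and $a_v\neq0$ for all $v\in\Sigma$. In that case it is a finite union of oriented flat tori of dimension $r$, of total volume*
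$$2^{1-|\Sigma|}L^*_{S,T}(\chi_a,0).$$

*Proof.* Involutions of $\mathbf G(K)$ with invariant $a$ exist if and only if $a_v\ne0$ for all $v\in\Sigma$. They form one conjugacy class, with centralizer $\mathbf T(K)\rtimes\mathbb Z/2$.

At $v\notin S\cup T$, such an involution fixes a vertex if and only if $a$ has even valuation. Since $v$ is odd, the fixed vertices then form one orbit $\mathbf T(K_v)/\mathbf T(\mathcal O_v)$.

At $\mathfrak q$, all involutions in the coset of $J$ modulo the principal congruence subgroup are conjugate under that subgroup. So $gy=yj$ is solvable if and only if $a_{\mathfrak q}$ is the nonsquare unit class. Modulo $\pm1$, the solutions form two copies of $\mathbf T(K_{\mathfrak q})/\mathbf T_1$, where $\mathbf T_1$ has index $q+1$. The $\mathbb Z/2$ interchanges the two copies. Therefore
$$\mathcal X_a=\mathbf T(K)\backslash\Bigl(\prod_{v\in V}Z_v^g\times\mathbf T(\mathbb A^S)\big/\mathbf T_1\prod_{v\notin S\cup T}\mathbf T(\mathcal O_v)\Bigr).$$

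For $F=K$ or $E$, normalize the Haar measures on the groups $F_w^\times$ as follows. Outside $S$ the units have volume $1$. Above $S$ the set $\{1\le|x|_w<e^N\}$ has volume asymptotic to $N$. By the class number formula, the group of idele classes of norm one has volume $|\zeta^*_{F,S}(0)|$ relative to $d\log|\cdot|_F$.

Give $\mathbf T$ the quotient measures. Since $|x|_E=|x|_K^2$ on ideles of $K$, the volume of $\mathbf T(K)\backslash\mathbf T(\mathbb A)$ is $2L_S^*(\chi_a,0)$. For the same reason, $\mathbf T(K_v)$ has volume $2$ for $v\in\Sigma$. The groups $\mathbf T(\mathcal O_v)$ have volume $1$ for $v\notin S$, and for $v\in V$ the measure matches the length on $Z_v^g$. The volume of $\mathcal X_a$ is therefore $2^{1-|\Sigma|}(q+1)L^*_S(\chi_a,0)$. Finally, $q+1$ is the $T$-modification factor of $\chi_a$. ∎

## 4. The fundamental class

We will construct a class in the equivariant $K$-homology of $\mathcal X$ as a product of local classes, using Kasparov's theory [Kas88]. The classes at finite places are analogues of the chamber homology cycles of Baum–Higson–Plymen [BHP93].

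**Lemma 4.1.** *For $v\in V$ there are a class $\xi_v\in KK_1^{\widetilde G_v}(C_0(Z_v),\mathbb C)$ and a number $m_v\in\{\pm i|H_v|/2\}$ with the following property.*

*Let $g\in\widetilde G_v$ have order $4$, with centralizer $\widetilde T$ and fixed set $F\subset Z_v$. Let $p\colon Z_v\to F$ be the nearest point projection. Then there is a $\widetilde T$-equivariant $K$-theory class $\tau_v$ supported on $F$, whose restriction to $F$ is a virtual character $e_v$ of $\widetilde T$ with $e_v(g)\ne0$, such that:*

1. *if $F$ is a point, then $p_*(\tau_v\cap\xi_v)=0$;*
2. *if $F$ is a line, then $p_*(\tau_v\cap\xi_v)=f_v\cdot[F]$ for a virtual character $f_v$ of $\widetilde T$ with $f_v(g)=m_ve_v(g)$.*

*Proof.* In case (1) the group $\widetilde T$ is compact and $K_1^{\widetilde T}(\mathrm{pt})=0$, so only $\tau_v$ has to be found. The elements $g$ in case (2) are all conjugate, and $g$ determines the orientation of $F$. So the sign of $m_v$ will not depend on $g$. The group $\widetilde T$ is abelian, so characters of its maximal compact subgroup extend to it.

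*Complex places.* Let $\xi_v$ be the Dirac class of hyperbolic $3$-space, which is $\mathrm{SL}_2(\mathbb C)$-equivariant. Let $\tau_v$ be the spinor Thom class of the normal bundle of $F$. Then $e_v(g)=\pm(i-i^{-1})$ and $f_v=\pm1$, so $m_v=\pm i/2$.

*Real places.* Embed $Z_v$ in hyperbolic $3$-space. The group $\widetilde G_v$ permutes the two complementary half-spaces through the character $\sigma=\operatorname{sgn}\det$. Hence $1-\sigma$ defines a class supported on $Z_v$. Let $\xi_v$ be its cap product with the Dirac class, pushed forward to $Z_v$.

In case (1), take the Bott class for $\tau_v$. In case (2), $\widetilde T$ permutes the two components of $Z_v\setminus F$ through $\sigma$, and we take $\tau_v=1-\sigma$. The product of the two supported classes is a multiple of the Thom class of $F$ in $3$-space, and it restricts to $(1-\sigma)^2$. Thus $e_v(g)=2$ and $f_v(g)=\pm4/(2i)$, so $m_v=\pm i$.

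*Finite places.* Subdivide the tree barycentrically. Let $I$ be the stabilizer of a half-edge, and let $P$ and $N$ be the stabilizers of its vertex and its midpoint. There is an exact sequence
$$K_1^{\widetilde G_v}(Z_v)\to R(I)\to R(P)\oplus R(N),$$
whose maps are restriction to the open half-edges and, up to sign, induction.

Modulo $v$, the group $I$ fixes a line. Let $\eta$ be the eigenvalue on this line, composed with an embedding of the multiplicative group of the algebraically closed residue field into $\mathbb C^\times$. The principal series $\operatorname{Ind}_I^P\eta$ and $\operatorname{Ind}_I^P\eta^{-1}$ have the same character. The group $N$ interchanges $\eta$ and $\eta^{-1}$. So $\eta-\eta^{-1}$ lifts to a class $\xi_v$.

In both cases $\widetilde T$ acts transitively on the half-edges leaving $F$, and their common stabilizer does not contain $g$. Choose a character $\nu$ of $\widetilde T$ that is trivial on this stabilizer and has $\nu(g)=-1$. Then $\tau_v=1-\nu$ defines a class supported on $F$.

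In case (2), $\widetilde T$ is the product of $\mathbb Z$ and its maximal compact subgroup $\widetilde T^c$. So $K_1^{\widetilde T}(F)=R(\widetilde T^c)\cdot[F]$, and the coefficient is detected on one open half-edge. It equals $\pm(1-\nu)(\eta-\eta^{-1})$, so $m_v=\pm2i$. ∎

Restrict the exterior product of the $\xi_v$ to $\Gamma$, and multiply it by the class of the discrete $\Gamma\times C$-set $Y$. Since $\Gamma$ acts freely and properly on $Z\times Y$, the result descends to a class $\xi\in K_r^C(\mathcal X)$.

Write $R(C)=\mathbb Z[s]/(s^4-1)$ with $s(j)=i$, and map it to $\Lambda=\mathbb Q_2(i)$ by evaluation at $j$. The localization theorem [Seg68] and the Chern character give an isomorphism
$$\operatorname{ch}_j\colon K_C^*(\mathcal X)\otimes_{R(C)}\Lambda\xrightarrow{\ \sim\ }H^*(\mathcal X^j,\Lambda).$$

**Proposition 4.2.** *With a sign independent of $y\in K_C^r(\mathcal X)$, we have*
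$$\langle y,\xi\rangle(j)=\pm\prod_{v\in V}m_v\cdot\sum_{a\in W^-}\int_{\mathcal X_a}\operatorname{ch}_j(y).$$
*In particular, only the component of degree $r$ of $\operatorname{ch}_j(y)$ contributes.*

*Proof.* Near each component of $\mathcal X^j$, the product of the $\tau_v$ descends to a class $\tau$ supported on that component. Its restriction is a flat virtual bundle on which $j$ acts through $g$. So $\operatorname{ch}_j(\tau)=\prod e_v(g)$, which is invertible. After tensoring with $\Lambda$, we may therefore assume that $y=\tau\cdot p^*y'$ for a class $y'$ on one component.

Descent commutes with exterior products and cap products. Hence $\langle y,\xi\rangle$ is the pairing of $y'$ with the descent of $\bigotimes_vp_*(\tau_v\cap\xi_v)$. By Lemma 4.1, this is zero unless $a_v=0$ for all $v\in V$.

In the remaining case, it is the index of the Dirac operator of a flat torus, twisted by $y'$ and by the flat virtual bundle $\bigotimes f_v$. Its value at $j$ is $\prod f_v(g)\int\operatorname{ch}_j(y')$, as required. ∎

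## 5. Kummer classes and integrality

We will realize the numerators in (2.2) by $K$-theory classes on all of $\mathcal X$. Identify $\mathbb Z_2(1)$ with $\mathbb Z_2$ through $\bar K\subset\mathbb C$.

Let $\mathfrak Q$ be a prime of $\bar K$ above $\mathfrak q$, with valuation ring $\mathcal O_{\mathfrak Q}$. An element $x\equiv1\pmod{\mathfrak Q}$ has a unique $2^n$-th root $x_{n,\mathfrak Q}\equiv1\pmod{\mathfrak Q}$. If $x$ is congruent to $1$ modulo both $\mathfrak Q$ and $\mathfrak Q_0$, put
$$\lambda_{\mathfrak Q}(x)=(x_{n,\mathfrak Q}/x_{n,\mathfrak Q_0})_n\in\mathbb Z_2(1).$$

**Lemma 5.1.** *The $\lambda_{\mathfrak Q}$ generate $\operatorname{Hom}(U_{S,T},\mathbb Z_2)$ over $\mathbb Z_2$.*

*Proof.* Suppose that all $\lambda_{\mathfrak Q}(x)$ are even. Then one square root of $x$ is congruent to $1$ modulo every $\mathfrak Q$. This property characterizes the root and is invariant under $\operatorname{Gal}(\bar K/L)$, so the root lies in $U_{S,T}$. Thus the $\lambda_{\mathfrak Q}$ span the dual of $U_{S,T}/U_{S,T}^2$, and Nakayama's lemma applies. ∎

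Let $KU$ denote $2$-complete complex $K$-theory. Put $\mathcal E=KU^{BC}$ and $\mathcal E(\mathcal X)=KU^{\mathcal X_{hC}}$, where $\mathcal X_{hC}$ is the Borel construction. Since $C$ is a $2$-group, the Atiyah–Segal theorem [AS69] identifies these ring spectra with the $2$-completed equivariant $K$-theory of a point and of $\mathcal X$. Thus $\pi_0\mathcal E=\mathbb Z_2[s]/(s^4-1)$ and $\pi_1\mathcal E=0$. The class $\xi$ defines an $\mathcal E$-linear map $\mathcal E(\mathcal X)\to\Sigma^{-r}\mathcal E$ that induces the index pairing.

Put $t=s+s^{-1}$. For an $\mathcal E$-module $M$, write $M/t$ for the cone of $t$. The essential point is that
$$\pi_{2n}(\mathcal E/t)=\mathbb Z_2[s]/(s^2+1)=\mathbb Z_2[i]. \tag{5.1}$$

By *localization* we mean inverting $2$ and $1-s^2$. This turns $\pi_0\mathcal E$ into $\Lambda$ and $t$ into $0$. The localization of $\mathcal E/t$ is free on $1$ and an odd class $\epsilon$. So the localization of $\pi_*(\mathcal E(\mathcal X)/t)$ is, up to periodicity,
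$$H^*(\mathcal X^j,\Lambda)\oplus H^*(\mathcal X^j,\Lambda)\,\epsilon.$$

The fundamental group of a component of $\mathcal X_a$, $a\in W^-$, is a lattice in $\mathbf T(K)$. The root $\alpha$ maps a subgroup of finite index of it onto a lattice in the $\chi_a$-eigenspace of $U_{S,T}$. Hence $\lambda_{\mathfrak Q}\circ\alpha$ is a class in $H^1(\mathcal X_a,\Lambda)$.

**Proposition 5.2.** *For each $\mathfrak Q$ there is a class $\omega_{\mathfrak Q}\in\pi_1(\mathcal E(\mathcal X)/t)$ whose localization on each component of $\mathcal X_a$, $a\in W^-$, has the form*
$$i\,(\lambda_{\mathfrak Q}\circ\alpha)+b\,\epsilon,\qquad b\in H^0.$$

*Proof.* Since $Z$ is contractible, each component of $\mathcal X_{hC}$ is the classifying space of a group
$$\Pi=\{g\in\Gamma: gy=y\,\theta(g)\text{ for some }\theta(g)\in C\}.$$
Its map to $BC$ is induced by $\theta$. We regard $t=s\oplus s^{-1}$ as a representation of $\Pi$ through $\theta$. Let $\rho\colon\Pi\to\mathrm{SL}_2(\bar K)$ be the inclusion.

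By the definition of the level at $\mathfrak q$, the representation $\rho$ has a stable $\mathcal O_{\mathfrak Q_0}$-lattice whose reduction is isomorphic to that of $t$. Write $\mathfrak Q=\gamma\mathfrak Q_0$ with $\gamma\in\operatorname{Gal}(\bar K/K)$. On $\Gamma$ we have $\gamma(g)=\psi_\gamma(g)g$ for a character $\psi_\gamma\colon\Gamma\to\{\pm1\}$. The character of $t$ is rational. Transport by $\gamma$ therefore shows that $\rho$ has a stable $\mathcal O_{\mathfrak Q}$-lattice whose reduction is isomorphic to that of $\psi_\gamma t$.

The rings $\mathcal O_{\mathfrak Q}$ are henselian of odd residue characteristic. By rigidity [Gab92], reduction to the residue field is an equivalence on $2$-complete algebraic $K$-theory. An isomorphism between the reductions of two representations of $\Pi$ thus gives a homotopy between their classes in $K(\mathcal O_{\mathfrak Q})_2^\wedge$, and hence in $KU^{B\Pi}$. We obtain homotopies
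$$t\simeq\rho\simeq\psi_\gamma t.$$
Their composite is a null-homotopy of $t(1-\psi_\gamma)$. This is the same thing as a class in $\pi_1(KU^{B\Pi}/t)$ with boundary $1-\psi_\gamma$. Doing this on every component defines $\omega_{\mathfrak Q}$.

We may compute the localization on a finite cover of a fixed component. The Borel construction of a suitable cover is $BU\times BC$, where $C$ is identified with $\langle g\rangle$ and $U$ centralizes $g$. We take $U$ so small that its eigenvalue $x\colon U\to\bar K^\times$ on the $i$-eigenline of $g$ is congruent to $1$ modulo $\mathfrak Q_0$ and $\mathfrak Q$. Then
$$\rho|_{U\times C}=xs\oplus x^{-1}s^{-1},\qquad x^2=\alpha.$$
The lattices and the isomorphisms of their reductions respect the eigenspaces of $g$. So each of the two homotopies is a sum of homotopies between line bundles.

The $2$-completion of $B\bar K^\times$ is $K(\mathbb Z_2(1),2)$. The homotopy $x\simeq1$ obtained at $\mathfrak Q$ comes from the unique $2$-divisibility of $1+\mathfrak Q\mathcal O_{\mathfrak Q}$. It is therefore the one given by the system of roots $(x_{n,\mathfrak Q})_n$. The homotopies at $\mathfrak Q$ and at $\mathfrak Q_0$ thus differ by the loop $\lambda_{\mathfrak Q}\circ x\in H^1(U,\mathbb Z_2)$.

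It follows that on $BU\times BC$ the class $\omega_{\mathfrak Q}$ is the sum of two terms. The first comes from the isomorphism $t\simeq\psi_\gamma t$ of representations of $C$. It is pulled back from $\pi_1(\mathcal E/t)$, so it localizes to a constant multiple of $\epsilon$. The second is the image of $(s-s^{-1})(\lambda_{\mathfrak Q}\circ x)$, up to a universal sign that we absorb into $\omega_{\mathfrak Q}$. It localizes to $2i(\lambda_{\mathfrak Q}\circ x)=i(\lambda_{\mathfrak Q}\circ\alpha)$. ∎

**Theorem 5.3.** *In the setting of Section 3, suppose that $W^-\neq\emptyset$. Then every element of $\mathcal I_{S,T,V}$ restricts to an element of $\mathcal O(W^-)$.*

*Proof.* By Lemma 5.1, it suffices to treat $\Theta_\varphi$ with $\varphi_k=\lambda_{\mathfrak Q_k}$.

Lemma A.1 gives an $\mathcal E$-linear product on $\mathcal E/t$ with left unit $1$. It induces a product on $\mathcal E(\mathcal X)/t=\mathcal E(\mathcal X)\otimes_{\mathcal E}\mathcal E/t$. Form
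$$\omega=\omega_{\mathfrak Q_1}(\omega_{\mathfrak Q_2}(\cdots\omega_{\mathfrak Q_r})),$$
with $\omega=1$ if $r=0$. Expand the localization of $\omega$ on $\mathcal X_a$ by Proposition 5.2. A term involving a factor $b\epsilon$ has cohomological degree less than $r$, whatever the products involving $\epsilon$ may be. So the part of degree $r$ is $\pm i^r\bigwedge_k(\varphi_k\circ\alpha)$.

By Proposition 3.2 and (2.2),
$$\int_{\mathcal X_a}\bigwedge_k(\varphi_k\circ\alpha)=\operatorname{vol}(\mathcal X_a)\,\frac{\det(\varphi_k(x_l))}{\det(\log|x_l|_{w_k})}=(-1)^r\,2^{1-|\Sigma|}\,\Theta_\varphi(a).$$
The first and last expressions both vanish when $\mathcal X_a$ is empty.

Let $\psi\colon H\to\{\pm1\}$ be a character. Composed with the reduced norm $\mathbf G(K)\to H$, it defines a flat line bundle on $\mathcal X$, whose localization on $\mathcal X_a$ is $\psi(-1)\psi(a)$. The pairing $\langle\psi\omega,\xi\rangle$ lies in $\pi_{2r}(\mathcal E/t)$, which is $\mathbb Z_2[i]$ by (5.1). By Proposition 4.2 and (3.1), it equals a power of $i$ times
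$$\prod_{v\in V}\frac{|H_v|}{2}\cdot2^{1-|\Sigma|}\sum_{a\in W^-}\psi(a)\Theta_\varphi(a)=\frac1{|W^-|}\sum_{a\in W^-}\psi(a)\Theta_\varphi(a).$$
Thus all Fourier coefficients of $\Theta_\varphi|_{W^-}$ lie in $\mathbb Q_2\cap\mathbb Z_2[i]=\mathbb Z_2$. ∎

## 6. Congruences when a dyadic degree is large

We will extract congruences for $u_K$ itself from Theorem 5.3. Condition (∗) is no longer assumed.

Let $\Sigma$ be a finite set of non-complex places containing the dyadic ones, and let $S$ be its union with the archimedean places. Let $H^+_\Sigma\subset H_S$ consist of the classes that are positive at the real places outside $\Sigma$. These are the $a$ for which $K(\sqrt a)/K$ is unramified outside $\Sigma$. Fix a dyadic place $v_0$, and put $\Sigma'=\Sigma\setminus\{v_0\}$.

**Definition 6.1.** An affine subspace $A\subset H_\Sigma^+$ is *anisotropic* if $a_v\neq0$ for all $a\in A$ and all $v\in\Sigma'$. Equivalently, there are elements $g_v\in H_v$, for $v\in\Sigma'$, such that $\langle a,g_v\rangle_v=1$ for all $a\in A$.

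An affine subspace $\mathcal A\subset H^+_\Sigma$ has *property* (P) if there is a function $u^*\colon\mathcal A\to\mathbb Z_2^\times$ such that:

1. $u^*(a)=u_K(a)$ whenever $a_{v_0}\ne0$;
2. $u^*|_A\in\mathcal O(A)$ for every anisotropic $A\subset\mathcal A$.

Let $N$ be the number of non-complex places in $S$. Put
$$n=[K_{v_0}:\mathbb Q_2],\qquad\kappa=\dim H_S-r_2(K)=N+\operatorname{rk}_2\operatorname{Cl}_S(K).$$
Throughout this section we fix an integer $m\ge1$ and assume
$$n\ge20(m+1)\kappa. \tag{6.1}$$

Given elements $g_v\in H_v$ for $v\in\Sigma'$, define
$$P=\{x\in H^+_\Sigma:\langle x,g_v\rangle_v=0\text{ for }v\in\Sigma'\},$$
$$Q=\{b\in H_S:b_{v_0}=0\text{ and }b_v\in\mathbb F_2g_v\text{ for }v\in\Sigma'\}.$$
By (PT), the image of $P$ in $H_{v_0}$ has dimension at least $n/2-N$, and $\dim Q\le\kappa-1$.

**Proposition 6.2.** *Let $A$ be anisotropic of dimension at most $m$. Suppose that $0\notin A$ and that the span of $A$ injects into $H_{v_0}$. Then $u_K|_A\in\mathcal O(A)$.*

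*Proof.* Choose $g_v$ as in Definition 6.1. We will add at most $\kappa$ primes to $\Sigma$. By (6.1), the image of $P$ in $H_{v_0}$ will always have dimension at least $8(m+1)\kappa$, where $\kappa$ keeps its original value. This leaves room for all the choices below.

*Step 1: we arrange that $Q=0$ and that $|\Sigma|$ is even.* This is a Chebotarev argument in the style of [MR04]. Choose $x\in P$ whose image in $H_{v_0}$ lies outside the span of $A$. If $Q\ne0$, choose also $0\neq b_0\in Q$. Since $b_0$ vanishes at $v_0$, it is independent of $x$ and of the span of $A$. So there is a prime $v'\notin S$ at which $x$, $b_0$ and all elements of $A$ are nonsquares.

Add $v'$ to $\Sigma$, and let $g_{v'}$ be the class of a uniformizer. Then $A$ remains anisotropic. If $b$ lies in the new group $Q$, Hilbert reciprocity gives $\langle x,b\rangle_{v'}=0$, and hence $b_{v'}=0$. So $b$ lies in the old group $Q$ and differs from $b_0$. At most $\kappa-1$ repetitions give $Q=0$. One more repetition, without $b_0$, fixes the parity if necessary.

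*Step 2: we choose the field $L$ and the prime $\mathfrak q$.* The linear forms $\langle\,\cdot\,,g_v\rangle_v$, $v\in\Sigma'$, are now independent on $H_\Sigma^+$. Indeed, a relation among them, corrected by signs at the real places outside $\Sigma$, is a vector in $\bigoplus_{v\in S}H_v$ that annihilates $H_S$. By (PT) this vector comes from an element of $Q$.

Choose elements $x_v\in H^+_\Sigma$ dual to these forms, and an element $x_0\in P$. After modifying them by elements of $P$, we may assume that their images in $H_{v_0}$ are independent modulo the span of $A$. Let $W$ be spanned by $A$, $x_0$ and the $x_v$, and put $L=K(\sqrt W)$. Then $W$ injects into $H_{v_0}$, so $G_{v_0}=G$.

Choose a prime $\mathfrak q\notin S$ of large residue characteristic at which $x_0$ and all elements of $A$ are nonsquares. Its Frobenius and the forms $\langle\,\cdot\,,g_v\rangle_v$ are independent on $W$.

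*Step 3: we choose $V$.* The group $H^+_\Sigma$ has index at most $2$ in $\Omega=H^+_{\Sigma\cup\{\mathfrak q\}}$. Using $P$ once more, choose a subspace $W^\sharp\subset\Omega$ that injects into $H_{v_0}$ and satisfies
$$W^\sharp\cap H^+_\Sigma=W,\qquad W^\sharp+H^+_\Sigma=\Omega.$$
Let $V_f$ be a set of primes outside $S\cup\{\mathfrak q\}$ whose Frobenius elements form a basis of the dual of $\Omega/W^\sharp=H_\Sigma^+/W$. Put $S_1=S\cup V_f$, $V=S_1\setminus\Sigma$ and $T=\{\mathfrak q\}$. The classes vanishing at all places of $V$ form the subspace $W$ of $H_{S_1}$, and the subspace $W^\sharp$ of $H_{S_1\cup T}$.

Condition (∗) holds for $S_1$. Indeed, suppose that $b\in H_{S_1}$ vanishes on $\Sigma$. Reciprocity against $H^+_\Sigma$ and the independence of the Frobenius elements show that $b$ has even valuation on $V_f$. Hence $b\in Q=0$.

The group $\operatorname{Cl}^T_{S_1}(L)$ has odd order. If not, its $G$-coinvariants would give a quadratic extension $M/L$ that is Galois over $K$, split above $S_1$ and unramified outside $\mathfrak q$. The decomposition group of $v_0$ in $\operatorname{Gal}(M/K)$ would then be a complement to the central subgroup $\operatorname{Gal}(M/L)$. So $M=L(\sqrt b)$ with $0\ne b\in H$ and $b_{v_0}=0$. But $b$ would lie in $W^\sharp$, which injects into $H_{v_0}$.

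*Step 4: conclusion.* Regard $g_v$ as an element of $G_v$ by local reciprocity. By Proposition 2.4 and Theorem 5.3,
$$u_K\prod_{v\in\Sigma'}(1-g_v)\in\mathcal O(W^-).$$
On $W^-$, the product is $2^{|\Sigma'|}$ times the indicator function of an affine subspace $A'\supset A$. By Step 2, $|A'|=|W^-|/2^{|\Sigma'|}$. Hence $\sum_{A'}\psi u_K\equiv0\pmod{|A'|}$ for every character $\psi$. This says that $u_K|_{A'}\in\mathcal O(A')$, and we restrict to $A$. ∎

**Proposition 6.3.** *Let $A$ be anisotropic of dimension at most $m$, and suppose that $a_{v_0}\ne0$ for all $a\in A$. Then $u_K|_A\in\mathcal O(A)$.*

*Proof.* We check the criterion of Lemma 2.2, writing $D=D_{u_K}$. Given $a$ and $e_1,\dots,e_k$, choose $f_1,\dots,f_k\in P$ whose images in $H_{v_0}$ are independent modulo the span of $A$. Apply the identity
$$D(a;e_1,\dots)=D(a;f_1,\dots)+D(a+f_1;e_1+f_1,\dots)$$
in each direction. This writes $D(a;e_1,\dots,e_k)$ as a sum indexed by the subsets $I\subset\{1,\dots,k\}$. The term for $I$ has base point $a+\sum_{l\in I}f_l$. Its directions are $e_l+f_l$ for $l\in I$ and $f_l$ for $l\notin I$.

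These $k+1$ vectors are independent in $H_{v_0}$, because $a+\sum_{l\in I}e_l$ does not vanish there. The affine space they define lies in $A+P$, so it is anisotropic. By Proposition 6.2, each term is divisible by $2^k$. ∎

**Proposition 6.4.** *Under (6.1), every affine subspace $\mathcal A\subset H_\Sigma^+$ of dimension at most $m$ has property* (P).

*Proof.* For each $v\in\Sigma'$, choose a subspace $E_v\subset H_v$ of dimension at most $m+1$ that induces every linear form on the image of the span of $\mathcal A$. The elements of $H^+_\Sigma$ orthogonal to all the $E_v$ have an image of dimension at least $n/2-(m+1)\kappa$ in $H_{v_0}$. Among them choose a subspace $B$ of dimension $m$ that injects into $H_{v_0}$ modulo the span of $\mathcal A$. If $A\subset\mathcal A$ is anisotropic, then so is $A+B$. Define
$$u'(a)=-\sum_{0\ne b\in B}u_K(a+b),\qquad u^*(a)=\begin{cases}u_K(a)&\text{if }a_{v_0}\ne0,\\ u'(a)&\text{if }a_{v_0}=0.\end{cases}$$
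Both functions take values in $\mathbb Z_2^\times$.

Let $A\subset\mathcal A$ be anisotropic. Proposition 6.3 applies to $A+b$ for each $b\ne0$, so $u'|_A\in\mathcal O(A)$. It also applies to $a+B$ when $a\in A$ and $a_{v_0}\ne0$, and this gives $u'(a)\equiv u_K(a)\pmod{2^m}$. Hence $u^*\equiv u'\pmod{2^m}$ on $A$. By Lemma 2.2, every function divisible by $2^m$ lies in $\mathcal O(A)$. So $u^*|_A\in\mathcal O(A)$. ∎

## 7. Descent through cubic and quartic fields

We will remove hypothesis (6.1), keeping the other notation of Section 6. For an extension of $K$, we replace $\Sigma$ by the set of non-complex places above it.

We need the following result of Bhargava–Shankar–Wang [BSW15, Thm. 6(b) and Cor. 7].

> Consider the $S_3$-cubic extensions of a number field with prescribed completions at the archimedean places and at finitely many primes. A positive proportion of them have odd relative class number.

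The family itself has positive density by [BSW15, Thm. 2].

**Lemma 7.1.** *There are extensions $K_3/K$ and $K_4/K$ of degrees $3$ and $4$, and a class $x\in H^+_\Sigma(K_3)$ of trivial norm, with the following properties.*

1. $\operatorname{Ind}_{K_4}^K1=1+\operatorname{Ind}_{K_3}^K\chi_x$.
2. *Each non-complex place of $S$ has a single non-complex place of $K_3$ above it, of odd degree. The class $x$ is nontrivial above $v_0$.*
3. *There is a single place of $K_4$ above $v_0$. For $v\in\Sigma$, the group $H_v$ injects into $H_w$ for every non-complex place $w\mid v$ of $K_4$.*
4. $\kappa(K_3)=\kappa(K)$ *and* $\kappa(K_4)\le2\kappa(K)$.

*Proof.* Choose $K_3$ with odd relative class number, inert at the finite places of $S$ and of type $\mathbb R\times\mathbb C$ at every real place. Neither $N$ nor the $2$-rank of the $S$-class group changes, so $\kappa(K_3)=\kappa(K)$.

Since the degree is odd, $H_S(K_3)$ is the direct sum of $H_S(K)$ and the kernel of the norm. The local group above $v_0$ has a similar decomposition, which is orthogonal, and its norm kernel has dimension $2n>0$. The image of $H_S(K_3)$ in this local group contains its annihilator. So some $x\in H_S(K_3)$ of trivial norm is nontrivial above $v_0$. The norm condition makes $x$ totally positive. This proves (2).

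Let $M\subset\mathbb F_2^3$ be the sum-zero submodule of the permutation module of $K_3$. The class $x$ lies in $H^1(K,M)$. It therefore defines a homomorphism $\operatorname{Gal}(\bar K/K)\to M\rtimes S_3=S_4$, and hence a quartic algebra $K_4$. This is the classical correspondence between quartic fields and their cubic resolvents. Decomposing the functions on $M$ into characters gives (1).

At a finite place of $S$, the decomposition group is $C_3$ or $A_4$. At $v_0$ it is $A_4$, since $x$ is nontrivial there. In particular $K_4$ is a field. Neither $C_3$ nor $A_4$ has a quotient of order $2$, which proves (3) at finite places; at real places it is clear. At a real place the decomposition group is generated by a transposition, so
$$r_2(K_4)=r_2(K)+r_2(K_3).$$

The permutation module $\mathbb F_2^4$ has a filtration with quotients $\mathbb F_2$, $M$ and $\mathbb F_2$, and this filtration splits over $S_3$. Since $x$ is unramified outside $S$, every inertia group outside $S$ lies in a conjugate of $S_3$. The filtration therefore remains exact after direct image from the generic point to $\operatorname{Spec}\mathcal O_{K,S}$. Taking $H^1$ gives
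$$\dim H_S(K_4)\le2\dim H_S(K)+\bigl(\dim H_S(K_3)-\dim H_S(K)\bigr).$$
Subtracting $r_2(K_4)$, we find $\kappa(K_4)\le\kappa(K)+\kappa(K_3)$. ∎

**Theorem 7.2.** *For every number field $K$ and all $\Sigma$ and $v_0$ as in Section 6, every affine subspace $\mathcal A\subset H_\Sigma^+$ has property* (P).

*Proof.* Fix $m\ge\max(1,\dim\mathcal A)$. We argue by induction on the least $k\geq 0$ such that $2^kn\ge20(m+1)\kappa$. The case $k=0$ is Proposition 6.4.

Otherwise, take $K_3$, $K_4$ and $x$ from Lemma 7.1. For both fields, the ratio $n/\kappa$ at the place above $v_0$ is at least twice its value for $K$. The maps $a\mapsto a$ and $a\mapsto a+x$ embed $\mathcal A$ affinely into $H^+_\Sigma(K_4)$ and $H^+_\Sigma(K_3)$. By induction, the two images have property (P), with functions $u_4^*$ and $u_3^*$.

Both maps preserve nonvanishing at the places of $\Sigma$. For $K_4$ this is Lemma 7.1(3). For $K_3$ it holds because the local norm of $a+x$ is $a_v$. In particular, both maps send anisotropic subspaces to anisotropic subspaces. Put
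$$u^*(a)=u_4^*(a)/u_3^*(a+x).$$
On an anisotropic $A\subset\mathcal A$, this is a quotient of two units of $\mathcal O(A)$. If $a_{v_0}\ne0$, then Lemma 7.1(1) and Proposition 2.3(1) give
$$u^*(a)=u_{K_4}(a)/u_{K_3}(a+x)=u_K(a).\qquad∎$$

## 8. Special values at $s=0$

We now deduce the results stated in the introduction. Let $L=K(\sqrt W)$ and $G=\operatorname{Gal}(L/K)$.

**Theorem 8.1.** *Suppose that $1\ne c\in G$ lies in $G_v$ for every place $v$ that is dyadic or ramified in $L$. Then the zeta element is a basis of*
$$\det\nolimits_{\mathbb Z[G]}(C_{S,T})\otimes_{\mathbb Z[G]}\mathbb Z[G]/(1+c).$$

*Proof.* Only the prime $2$ is at issue. Let $\Sigma$ be the set of dyadic and ramified places, and let $A=\{a\in W:\chi_a(c)=-1\}$. By hypothesis, $a_v\ne0$ for all $a\in A$ and all $v\in\Sigma$. Theorem 7.2 with $\mathcal A=A$ shows that $u_K|_A$ lies in $\mathcal O(A)=\mathbb Z_2[G]/(1+c)$. It is then a unit of this ring, and Proposition 2.3(2) concludes. ∎

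Together with Proposition 2.4, this gives the equality of Fitting ideals predicted in [BKS16], modulo $1+c$.

**Corollary 8.2.** *Under the hypothesis of Theorem 8.1, and for any $(S,T,V)$ as in Section 2, the modules $\mathcal I_{S,T,V}$ and $\operatorname{Fitt}^r(H^1(C_{S,T})\otimes\mathbb Z_2)$ have the same image in $\mathbb Q_2[G]/(1+c)$.* ∎

**Theorem 8.3.** *Suppose that $\Sigma=S\setminus V$ has at least two elements and contains the dyadic places. Then the Rubin–Stark conjecture holds for $(L/K,S,T,V)$.*

*Proof.* We must show that every $\Theta_\varphi$ lies in $\mathbb Z_2[G]$. If $\Sigma$ contains a complex place, then $\Theta_\varphi=0$. Otherwise $W\subset H^+_\Sigma$. Fix a dyadic place $v_0$, and let $u^*$ be the function given by Theorem 7.2 for $\mathcal A=W$.

By Proposition 2.4, $\Theta_\varphi=u_K\Delta$ with $\Delta\in\prod_{v\in\Sigma'}I_v$. The function $\Theta_\varphi$ vanishes where $a_{v_0}=0$, hence so does $\Delta$. Thus $\Theta_\varphi=u^*\Delta$.

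It remains to show that $u^*\delta\in\mathbb Z_2[G]$ for each generator $\delta=\prod_{v\in\Sigma'}(1-g_v)$, with $g_v\in G_v$. The support $A$ of $\delta$ is either empty or an anisotropic affine subspace. In the second case, $u^*|_A$ is the restriction of some $f\in\mathbb Z_2[G]$, and $u^*\delta=f\delta$. ∎

**Example 8.4.** Over every $K$, Theorem 8.1 applies to infinitely many extensions of each degree $2^k$, with any prescribed set of ramified real places. Start from a quadratic extension with that signature in which no dyadic place splits.

Given $(L,c)$, choose two distinct new primes with Frobenius $c$ whose product has a totally positive generator $b$ that is a square at all dyadic and ramified places. This is possible by taking the primes in inverse ray classes. Then $L(\sqrt b)$, with the extension of $c$ that fixes $\sqrt b$, again satisfies the hypothesis.

## Appendix A. Products modulo a zero divisor

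The following is a variant of a standard argument (compare [Str99]). We include it because $t$ is a zero divisor in our application.

**Lemma A.1.** *Let $\mathcal E$ be a commutative ring spectrum with $\pi_1\mathcal E=0$ and $\pi_0\mathcal E$ reduced, and let $t\in\pi_0\mathcal E$. Then $\mathcal E/t$ has an $\mathcal E$-linear product for which the canonical map $\iota\colon\mathcal E\to\mathcal E/t$ is a left unit.*

*Proof.* Let $\partial\colon\mathcal E/t\to\Sigma\mathcal E$ be the boundary map. Since $t\iota=0$, multiplication by $t$ on $\mathcal E/t$ has the form $y\circ\partial$ with $y\in\pi_1(\mathcal E/t)$. As $\pi_1\mathcal E=0$, the map $\partial$ identifies $\pi_1(\mathcal E/t)$ with the annihilator of $t$ in $\pi_0\mathcal E$.

We also have $(\partial y)\circ\partial=t\partial=0$, so $\partial y$ is a multiple of $t$. In a reduced ring, a multiple of $t$ that is killed by $t$ is zero. Thus $y=0$, and $t$ acts by zero on $\mathcal E/t$.

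Consequently $\iota\otimes\mathrm{id}\colon\mathcal E/t\to\mathcal E/t\otimes_{\mathcal E}\mathcal E/t$ has a retraction. This retraction is the required product. ∎
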